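\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bC}{{\mathbf C}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dlog}{dlog}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{subs}[thm]{}

\title[The Monodromy Conjecture for arrangements: a short proof]
{A short proof of the Monodromy Conjecture for hyperplane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
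Budur, Musta\c{t}\u{a} and Teitler showed that the poles of the local
topological zeta function of a hyperplane arrangement give monodromy
eigenvalues, and that they are roots of the Bernstein-Sato polynomial if the
$n/d$ conjecture is true. We prove their theorem by a short induction, which
needs no explicit resolution and quotes nothing from matroid theory. In a
separate section we give an elementary proof of the $n/d$ conjecture, which
was recently established by Davis and Yang and by Wu.
\end{abstract}

\maketitle

\section{Introduction}

Fix a nonzero polynomial $f$ on $\bC^n$ and a log resolution
$\mu\colon Y\to\bC^n$ of its zero locus. Write
${\rm div}(f\circ\mu)=\sum_{i\in S}a_iE_i$ and
$K_{Y/\bC^n}=\sum_{i\in S}k_iE_i$, and let $E_I^\circ$ be the set of points
that lie on $E_i$ exactly for $i\in I$. To a point $x\in\bC^n$, J.~Denef and
F.~Loeser \cite{DL} attach the \emph{local topological zeta function}
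$$
Z_{f,x}(s)=\sum_{I\subseteq S}\chi\bigl(E_I^\circ\cap\mu^{-1}(x)\bigr)
\prod_{i\in I}\frac1{a_is+k_i+1}.
$$
It depends only on the germ at $x$ of the divisor of $f$, and equals $1$ if
$f(x)\ne0$. We write $Z_f$ for $Z_{f,0}$.

Let $M_{f,x}$ be the Milnor fiber of $f$ at $x$, and let $D$ be the Weyl
algebra. The \emph{Bernstein-Sato polynomial} $b_f$ is the monic generator of
the ideal of all $b\in\bC[s]$ with $b(s)f^s\in D[s]f^{s+1}$.

\begin{conj}[\cite{DL}]\label{conjMon}
Suppose that $f(0)=0$. For every pole $c$ of $Z_f$:
\begin{enumerate}
\item[(a)] the monodromy on $H^*(M_{f,x},\bC)$ has the eigenvalue
$\exp(2\pi ic)$ for at least one $x\in f^{-1}(0)$;
\item[(b)] $c$ is a root of $b_f$.
\end{enumerate}
\end{conj}

We say that $f$ defines a \emph{hyperplane arrangement} if it is a product of
polynomials of degree one, repetitions being allowed. The arrangement is
\emph{central} if the factors are linear forms, and \emph{essential} if these
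span the dual space. A central arrangement is \emph{decomposable} if, in
suitable linear coordinates, $f$ is a product of two nonconstant polynomials
with no variable in common. N.~Budur, M.~Musta\c{t}\u{a} and Z.~Teitler posed
the following \emph{$n/d$ conjecture}, and proved the theorem after it.

\begin{conj}[\cite{BMT}]\label{conjND}
A polynomial $g$ of degree $d$ that defines an indecomposable essential
central arrangement in $\bC^m$ satisfies $b_g(-m/d)=0$.
\end{conj}

\begin{thm}[{\cite[Theorem 1.3]{BMT}}]\label{thmMain}
Suppose that $f$ defines a hyperplane arrangement, not necessarily reduced or
central.
\begin{enumerate}
\item[(a)] Part {\rm (a)} of Conjecture~\ref{conjMon} is true for $f$.
\item[(b)] Conjecture~\ref{conjND} implies part {\rm (b)} of
Conjecture~\ref{conjMon} for $f$.
\end{enumerate}
\end{thm}

The proof in \cite{BMT} rests on two results quoted from \cite{STV}. One says
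that successively blowing up the dense edges produces a log resolution. The
other is H.~Crapo's theorem \cite{Cr} on the beta invariant of a connected
matroid. In Section~2 we give a complete proof of Theorem~\ref{thmMain} that
quotes neither. The first becomes unnecessary once we pass to the smallest
local model of $f$ that has the given pole. The case of the second that we
need comes from projecting the complement of the arrangement onto a product.
The argument also applies to $p$-adic zeta functions.

Conjecture~\ref{conjND} was proved in 2026. D.~Davis and R.~Yang \cite{DY} use
multivariate $V$-filtrations and mixed Hodge modules. L.~Wu \cite{Wu} uses
relative $D$-modules, the resolution of \cite{STV} and a logarithmic
Akizuki-Nakano theorem. Both papers find further roots of $b_g$, and both rely
on Theorem~\ref{thmMain} to reach Conjecture~\ref{conjMon}. In Section~3,
which is not needed for Theorem~\ref{thmMain}, we prove
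Conjecture~\ref{conjND} by a computation with residues and the Weyl algebra.

Several ingredients have appeared before. Versions for matroids of formulas
(\ref{eqProd}) and (\ref{eqCone}) below are in \cite[Theorem~5]{vdV} and
\cite[Theorem~1.12]{JKU}, and the resolution behind (\ref{eqCone}) is used in
\cite[1.3]{BSY}. The two identities in the proof of Lemma~\ref{lemChi} are
Crapo's deletion-contraction rule and T.~Brylawski's rule for series
connections \cite{Br}. The covering argument for eigenvalues is standard,
see \cite{CS}, and the passage from a local model back to $f$ is as in
\cite{BMT}. The sources for Section~3 are given there.

\section{Proof of Theorem \ref{thmMain}}

We use the following textbook facts, none of them special to arrangements.
The Euler characteristic of complex varieties is additive. The Euler
characteristic of the fibers of a morphism $X\to P$ is a constructible
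function on $P$, and if it is a constant $k$, then $\chi(X)=k\chi(P)$. The
polynomial $b_f$ is the least common multiple of the local polynomials
$b_{f,x}$, which are analytic invariants. Finally, if $g$ is homogeneous of
degree $d$, then $b_g=b_{g,0}$, and $M_{g,0}\simeq g^{-1}(1)$ with monodromy
given by multiplication by $\exp(2\pi i/d)$.

Let $f$ define an arrangement, and let $f(x)=0$. In suitable affine
coordinates centered at $x$ we have
\begin{equation}\label{eqModel}
f=u\cdot g(y_1,\ldots,y_m),\qquad u(x)\neq0,
\end{equation}
where $g$ defines an essential central arrangement in $\bC^m$. We call $g$ the
\emph{local model} of $f$ at $x$. Every local model of $g$ is also one of $f$,
since by homogeneity it occurs at points arbitrarily close to the origin.

\begin{prop}\label{propPoles}
Every pole $c$ of $Z_f$ equals $-m/d$ for some indecomposable local model of
$f$ of degree $d$ in $m$ variables.
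\end{prop}

\begin{proof}
If $g_1$ and $g_2$ are polynomials in disjoint sets of variables, the product
of their log resolutions is a log resolution of $g_1g_2$. Hence
\begin{equation}\label{eqProd}
Z_{g_1g_2}=Z_{g_1}Z_{g_2}.
\end{equation}
The case $g_2=1$ shows that $Z_{f,x}=Z_g$ in (\ref{eqModel}).

Next, let $g$ be homogeneous of degree $d>0$ on $\bC^m$. Take any log
resolution $\nu\colon Y\to\bP^{m-1}$ of the divisor of $g$, with data
$(E_i,a_i,k_i)$. The total space of $\nu^*\cO(-1)$ is then a log resolution of
$g$. Its divisors are the preimages of the $E_i$, with unchanged data, and the
zero section, with $(a,k+1)=(d,m)$. Its fiber over $0$ is the zero section,
and its fiber over $x\ne0$ is $\nu^{-1}([x])$. Partition $\bP^{m-1}$ into
finitely many subvarieties $P_\alpha$ on which all the functions
$p\mapsto\chi(E_I^\circ\cap\nu^{-1}(p))$ are constant, and pick
$[x_\alpha]\in P_\alpha$. Then
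\begin{equation}\label{eqCone}
(ds+m)Z_g=\sum_I\chi(E_I^\circ)\prod_{i\in I}\frac1{a_is+k_i+1}
=\sum_\alpha\chi(P_\alpha)Z_{g,x_\alpha}.
\end{equation}

Among the local models $g$ of $f$ such that $c$ is a pole of $Z_g$, choose one
with the fewest variables. In a decomposition $g=g_1g_2$, both factors would
be local models of $g$ in fewer variables. So $g$ is indecomposable by
(\ref{eqProd}). The local models of $g$ at nonzero points also have fewer
variables, so the right side of (\ref{eqCone}) has no pole at $c$. Therefore
$dc+m=0$.
\end{proof}

For an essential central arrangement $\cA$ in a vector space $V\neq0$, viewed
as a set of hyperplanes, let $U(\cA)\subseteq\bP(V)$ be its complement. Put
$\beta(\cA)=(-1)^{\dim V-1}\chi(U(\cA))$.

\begin{lem}[Crapo]\label{lemChi}
If $\cA$ is decomposable, then $\beta(\cA)=0$. Otherwise $\beta(\cA)>0$.
\end{lem}

\begin{proof}
The complement $U(\cA_1\times\cA_2)$ is a $\bC^*$-bundle over
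$U(\cA_1)\times U(\cA_2)$, which gives the first assertion. For the second we
use induction on the number of hyperplanes. If $\dim V=1$, then $U(\cA)$ is a
point. Otherwise pick $H=\{\ell=0\}$ in $\cA$. The arrangement
$\cA'=\cA\smallsetminus\{H\}$ is essential, because a line $L$ contained in
all its hyperplanes would give a decomposition $V=L\oplus H$ of $\cA$.

Suppose that $\cA'$ is indecomposable, and let $\cA''$ be the arrangement that
it cuts on $H$. Since $U(\cA')=U(\cA)\sqcup U(\cA'')$, induction gives
$\beta(\cA)=\beta(\cA')+\beta(\cA'')>0$.

Suppose instead that $\cA'=\cA_1\times\cA_2$ in $V_1\oplus V_2$. Write
$\ell=\ell_1+\ell_2$ with $\ell_i\in V_i^*$. Both terms are nonzero, as $\cA$
is indecomposable. The arrangement $\cB_i=\cA_i\cup\{\ker\ell_i\}$ in $V_i$ is
essential and has fewer hyperplanes than $\cA$. It is indecomposable, since a
factor not containing $\ker\ell_i$ would be a factor of $\cA$. The fiber of
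the projection $U(\cA)\to U(\cA_1)\times U(\cA_2)$ over $([v_1],[v_2])$ is
$$\{t\in\bC^*\mid \ell_1(v_1)+t\ell_2(v_2)\ne0\}.$$
Over $U(\cB_1)\times U(\cB_2)$ this is $\bC^*$ minus a point, and elsewhere it
is $\bC^*$ or empty. Thus $\chi(U(\cA))=-\chi(U(\cB_1))\chi(U(\cB_2))$, that
is, $\beta(\cA)=\beta(\cB_1)\beta(\cB_2)>0$.
\end{proof}

\begin{proof}[Proof of part {\rm (a)} of Theorem \ref{thmMain}]
Let $c$ be a pole of $Z_f$. By Proposition~\ref{propPoles}, $c=-m/d$ for an
indecomposable local model $g$ at some point $x$. Replacing $y_i$ by
$u^{1/d}y_i$ in (\ref{eqModel}), we get analytic coordinates at $x$ in which
$f=g$. So it suffices to show that every $d$-th root of unity $\zeta$ is an
eigenvalue of the monodromy on $H^*(g^{-1}(1),\bC)$.

The monodromy generates the deck group $\bZ/d$ of the covering
$g^{-1}(1)\to U$, where $U=\bP^{m-1}\smallsetminus\{g=0\}$. Replace $U$ by a
homotopy equivalent finite cell complex, and lift the cells. Each cell of $U$
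contributes one copy of the regular representation of $\bZ/d$ to the cochain
complex of the cover. The $\zeta$-eigenspace of this complex therefore has
Euler characteristic $\chi(U)$, which is nonzero by Lemma~\ref{lemChi}. Hence
it has nonzero cohomology.
\end{proof}

\begin{proof}[Proof of part {\rm (b)} of Theorem \ref{thmMain}]
For the local model $g$ at any point $x$, the same coordinates show that
$b_g=b_{f,x}$, so $b_g$ divides $b_f$. For the model given by
Proposition~\ref{propPoles}, Conjecture~\ref{conjND} says that $b_g(c)=0$.
\end{proof}

\begin{subs}{\bf The $p$-adic case.}
Suppose that the linear factors of $f$ are defined over $\bQ$. Then so are
its local models and their decompositions. Let $p$ be any prime, and let $R$
be the $\bQ[p^{\pm s}]$-algebra generated by the functions
$(1-p^{-ds-m})^{-1}$ attached to the indecomposable local models. We claim
that $\int_\Omega|f|_p^s\in R$ for every compact open
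$\Omega\subset\bQ_p^n$. This gives Proposition~\ref{propPoles} for the real
parts of the poles of Igusa's zeta function, and the $p$-adic statement
\cite[Theorem~2.8]{BMT} follows as above.

Cutting $\Omega$ into small pieces reduces the claim to the same claim for the
local models $g$ at points of $\Omega$. For these we use induction on $m$. If
$g$ is decomposable, apply Fubini's theorem. If $0\notin\Omega$, only models
in fewer variables occur. There remains the case of an indecomposable $g$ and
a ball $\Omega=p^k\bZ_p^m$, where homogeneity gives
$\int_\Omega|g|_p^s=(1-p^{-ds-m})^{-1}\int_{\Omega\smallsetminus p\Omega}|g|_p^s$.
\end{subs}

\section{Proof of Conjecture \ref{conjND}}

We now remove the hypothesis from part (b) of Theorem~\ref{thmMain}. Let
$f=\prod_j\ell_j^{d_j}$, of degree $d$, define an essential central
arrangement in $V=\bC^n$, with the $\ell_j$ pairwise non-proportional. We
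choose the numbering and the coordinates so that $\ell_i=x_i$ for $i\le n$.
Put
$$
\Phi=x_1\cdots x_nf^s=\prod_j\ell_j^{\lambda_j},\qquad
\omega=\sum_j\lambda_j\dlog\ell_j,
$$
so that $\lambda_j=d_js+1$ for $j\le n$, and $\lambda_j=d_js$ for $j>n$. For
$J=(j_1,\ldots,j_k)$ let
$e_J=\dlog\ell_{j_1}\wedge\cdots\wedge\dlog\ell_{j_k}$. Let $A$ be the
$\bC$-span of the $n$-forms $e_J$, and let $e=e_{(1,\ldots,n)}$. Thus
$\Phi e=f^sdx$.

We shall define rational functions $\langle e,\eta\rangle$ of $s$, for
$\eta\in A$, and prove that their poles are roots of $b_f$. For indecomposable
$f$ we then exhibit one with a pole at $-n/d$.

The pairing $\langle\ ,\,\rangle$ is known: it is the de Rham intersection
form, inverse to the contravariant form of V.~Schechtman and A.~Varchenko
\cite{SV}; see \cite{La}. The maps $\omega\wedge$ and $\iota_F$ below come
from the theory of quiver $D$-modules \cite{KV}. The exponents $\lambda_j$, at
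$s=-n/d$, occur in \cite[2.3]{BSY}. Varying the exponents, as we do with a
parameter $t$, is a strategy suggested by Budur and carried out by other means
in \cite{DY}. The case $t=0$ of Lemma~\ref{lemIndep} is due to M.~Brion and
M.~Vergne \cite{BV}, and Lemma~\ref{lemAnn} is an analog for generic $s$ of
U.~Walther's theorem on the annihilator of $1/f$ \cite[Theorem~5.3]{Wa}. We
prove what we need from these sources.

\begin{subs}{\bf Residues.}
A \emph{flat} is a subspace $F\subseteq V^*$ spanned by some of the $\ell_j$.
Put $f_F=\prod_{\ell_j\in F}\ell_j^{d_j}$ and
$\lambda_F=\sum_{\ell_j\in F}\lambda_j$. A \emph{flag} $\cF$ is a chain of
flats $0=F_0\subset\cdots\subset F_n$ with $\dim F_k=k$. The \emph{level} of
$\ell_j$ is the least $k$ with $\ell_j\in F_k$.

Choose coordinates such that $y_1,\ldots,y_k$ span $F_k$, and substitute
$y_k=z_k\cdots z_n$. If $\ell_j$ has level $k$, then $\ell_j/y_k$ is a
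polynomial in $z$ with nonzero constant term. For an $n$-form regular on
$\{f\ne0\}$, let $\Res_\cF$ be $(2\pi i)^{-n}$ times its integral over a small
torus $|z_1|=\cdots=|z_n|=\epsilon$. This vanishes on exact forms. By Cauchy's
formula, for every polynomial $h$ on $V$,
\begin{equation}\label{eqRes}
\Res_\cF(h\,e_J)=h(0)\det L_J,
\end{equation}
where row $i$ of $L_J$ is the unit vector indexed by the level of
$\ell_{j_i}$.

A form $a\in A$ is determined by the numbers $\Res_\cF a$. Indeed, suppose
that they all vanish. The residue of $a$ along $\{\ell_j=0\}$ lies in the space
$A$ of the restricted arrangement, so it is zero by induction on $n$. Then
$a/dx$ has no poles and is homogeneous of degree $-n$, so $a=0$.

Define a symmetric $\bC[s]$-bilinear pairing on $A[s]$ by
$$
\langle a,a'\rangle=\sum_\cF
\frac{\Res_\cF a\cdot\Res_\cF a'}{\lambda_{F_1}\cdots\lambda_{F_n}}\in\bC(s).
$$
Let $F$ be a flat of dimension $n-1$. The arrangement $f_F$ in $V/F^\perp$,
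with the same $\lambda_j$, has its own space $A_F$ and pairing
$\langle\ ,\,\rangle_F$. For $F=0$ these are $\bC$ and multiplication. If
$C=(c_1,\ldots,c_n)$ indexes a basis of $V^*$, put
$\iota_Fe_C=(-1)^{k-1}e_{C\smallsetminus c_k}$ when $C\smallsetminus c_k$
indexes a basis of $F$, and $\iota_Fe_C=0$ when there is no such $k$. By
(\ref{eqRes}), for every flag with $F_{n-1}=F$,
\begin{equation}\label{eqIota}
\Res_{F_0\subset\cdots\subset F_{n-1}}(\iota_Fe_C)=(-1)^{n-1}\Res_\cF e_C.
\end{equation}
Hence $\iota_F$ is a well-defined linear map $A\to A_F$. The sum of all the
$\iota_F$ is contraction with the Euler field. Contracting $dx_i\wedge a=0$
with that field gives
\begin{equation}\label{eqEuler}
x_ia=\sum_Fdx_i\wedge\iota_Fa\qquad(a\in A).
\end{equation}
\end{subs}

\begin{lem}\label{lemAdj}
For $a\in A_F$ and $\eta\in A$ we have
$\langle\omega\wedge a,\eta\rangle=\langle a,\iota_F\eta\rangle_F$.
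\end{lem}

\begin{proof}
We may take $a=e_J$ and $\eta=e_C$, where $J$ and $C$ index bases of $F$ and
$V^*$. Only the $n!$ flags given by the orderings of $C$ contribute on the
left. For such a flag, let $r_k$ be the minor of the $(n-1)\times n$ matrix
$L_J$ obtained by deleting column $k$, and let $r_{n+1}=0$. By (\ref{eqRes}),
\begin{align*}
\Res_\cF(\omega\wedge e_J)
&=\sum_{k=1}^n(-1)^{k-1}(\lambda_{F_k}-\lambda_{F_{k-1}})r_k\\
&=\sum_{k=1}^n(-1)^{k-1}\lambda_{F_k}(r_k+r_{k+1}).
\end{align*}
Let $k<n$. Then $r_k+r_{k+1}$ is the determinant obtained by merging columns
$k$ and $k+1$ into their sum, so it does not depend on $F_k$. The factor
$\lambda_{F_k}$ cancels against the denominator in the pairing. Exchanging
positions $k$ and $k+1$ in the ordering of $C$ changes only $F_k$, and
reverses the sign of $\Res_\cF e_C$. So the terms with $k<n$ cancel in pairs.
Finally, $r_n=0$ unless $F_{n-1}=F$, in which case $r_n$ is the residue of
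$e_J$ along $F_0\subset\cdots\subset F_{n-1}$. We conclude by (\ref{eqIota}).
\end{proof}

Let $t$ be a new variable, and let $\cM=\bC[x,f^{-1},s,t]\,\Phi^tdx$. The
algebra $D[s,t]$ acts on $\cM$ through the coefficient of $dx$.

\begin{lem}\label{lemIndep}
If a finite sum $\sum_\alpha\partial^\alpha(\Phi^ta_\alpha)$, with
$a_\alpha\in A[s,t]$, is zero in $\cM$, then every $a_\alpha$ is zero.
\end{lem}

\begin{proof}
Otherwise, divide by the largest possible power of $t$ and set $t=0$. We get
$\sum\partial^\alpha a_\alpha=0$, with $a_\alpha\in A[s]$ not all zero.
Multiply by a monomial $x^\gamma$, apply $\Res_\cF$ and integrate by parts. By
(\ref{eqRes}), the result is $\pm\gamma!\Res_\cF a_\gamma=0$. This holds for
all $\cF$ and $\gamma$, a contradiction.
\end{proof}

A polynomial vector field $\delta$ is \emph{logarithmic} if $f$ divides
$\delta(f)$, or equivalently, if each $\ell_j$ divides $\delta(\ell_j)$. Let
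$D(s)=D\otimes\bC(s)$, and let $\cI\subset D(s)$ be the left ideal generated
by the operators $\delta-s\delta(f)/f$ with $\delta$ logarithmic.

\begin{lem}\label{lemAnn}
Every $P\in D(s)$ with $Pf^s=0$ lies in $\cI$.
\end{lem}

\begin{proof}
Since $f\partial_i-s\partial_i(f)\in\cI$, some $f^kP$ is congruent modulo
$\cI$ to an operator of order zero. That operator kills $f^s$, so it is zero.
It is therefore enough to show that each $\ell_j$ acts injectively on
$N=D(s)/\cI$.

Suppose not, and choose $u\ne0$ in $N$ killed by as many of the $\ell_j$ as
possible. Let $F\ne0$ be their span, and write $f=f_Fh$. By maximality
$h^ku\ne0$ for all $k$, so $u\neq0$ in $N[h^{-1}]$. Take coordinates
$y_1,\ldots,y_n$ such that $y_1,\ldots,y_r$ span $F$. Put
$$
\nabla_i=\frac\partial{\partial y_i}-\frac sh\frac{\partial h}{\partial y_i},
\qquad\theta=\sum_{i\le r}\nabla_iy_i.
$$
The $y_i$ and $\nabla_i$ satisfy the relations of the Weyl algebra. The field
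$\delta=h\sum_{i\le r}y_i\,\partial/\partial y_i$ is logarithmic, and
$\delta-s\delta(f)/f=h(\theta-r-s\deg f_F)$. Hence $\theta$ multiplies the
class in $N[h^{-1}]$ of each monomial $y^\alpha\nabla^\gamma$ by a scalar in
$s\deg f_F+\bZ$. These scalars are nonzero, so $\theta$ is injective on the
span of those classes. But this span contains $h^ku$ for large $k$, and
$\theta h^ku=0$ because $y_1,\ldots,y_r$ kill $u$. This is a contradiction.
\end{proof}

\begin{prop}\label{propRoots}
For every $\eta\in A$, all poles of $\langle e,\eta\rangle$ are roots of
$b_f$.
\end{prop}

\begin{proof}
We use induction on $n$; for $n=0$ there are no poles. Let $\Lambda$ be the
$\bC[s]$-module of all $a\in A[s]$ such that
$\langle a,\eta\rangle\in\bC[s,b_f^{-1}]$ for every $\eta\in A$. It suffices
to show that $b_fe\in\Lambda$.

For a flat $F$ of dimension $n-1$, put $T_Fa=\omega\wedge\iota_Fa$. By
Lemma~\ref{lemAdj},
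$$
\langle T_Fa,\eta\rangle=\langle\iota_Fa,\iota_F\eta\rangle_F
=\langle a,T_F\eta\rangle.
$$
Thus $T_F\Lambda\subseteq\Lambda$. Moreover $T_Fe\in\Lambda$. Indeed,
$\iota_Fe=0$ unless $F$ is spanned by $n-1$ of the $x_i$. In that case the
inductive hypothesis applies to $f_F$ with these coordinates, and $b_{f_F}$
divides $b_f$, as we saw in Section~2.

For $\Gamma=\Lambda$ or $\Gamma=A[s]$, let $\cM_\Gamma\subseteq\cM$ be the
$\bC[\partial,t]$-module generated by $\Phi^t\Gamma$. Put
$$
N_\Gamma=\{u\in\cM\mid \Delta u\in\cM_\Gamma
\text{ for some nonzero }\Delta\in\bC[\partial]\}.
$$
This is a $\bC[\partial,s,t]$-module, and $\Delta u\in N_\Gamma$ with
$\Delta\ne0$ implies $u\in N_\Gamma$. We claim that it is a $D[s,t]$-module.
Let $v$ span the line $F^\perp$. On $n$-forms, $\partial_v$ is contraction
with $v$ followed by the exterior derivative. Since this contraction kills
$A_F$,
$$
\partial_v(\Phi^tdx_i\wedge\iota_Fa)=t\,x_i(v)\,\Phi^tT_Fa.
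$$
Together with (\ref{eqEuler}), this shows that for $a\in A[s]$,
\begin{equation}\label{eqStable}
x_i\Phi^ta\in N_\Gamma\quad\text{whenever $T_Fa\in\Gamma$ for all $F$.}
\end{equation}
This applies to every $a\in\Gamma$. As $[\Delta,x_i]\in\bC[\partial]$ for
$\Delta\in\bC[\partial]$, we get $x_i\cM_\Gamma\subseteq N_\Gamma$. Now if
$\Delta u\in\cM_\Gamma$ with $\Delta\neq0$, then
$\Delta x_iu=x_i\Delta u+[\Delta,x_i]u\in N_\Gamma$, so $x_iu\in N_\Gamma$.
The claim follows.

Let $\Psi=\Phi^te=\Phi^{t-1}f^sdx$. Clearly $\Psi\in N_{A[s]}$. By
(\ref{eqStable}) all $x_i\Psi$ lie in $N_\Lambda$, and hence so does $f\Psi$.
For logarithmic $\delta$, the function $\omega(\delta)$ is a polynomial, and
$$
(\delta-s\delta(f)/f)\Psi=(t-1)\,\omega(\delta)\Psi.
$$
Choose $P\in D[s]$ with $(b_f-Pf)f^s=0$. By Lemma~\ref{lemAnn}, there are
$Q\in D[s]$ and a nonzero $q\in\bC[s]$ such that
$$
q\,(b_f\Psi-Pf\Psi)=(t-1)Q\Psi.
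$$
Here $Pf\Psi\in N_\Lambda$ and $Q\Psi\in N_{A[s]}$. Apply a nonzero
$\Delta=\sum c_\alpha\partial^\alpha\in\bC[\partial]$ that carries these two
elements into $\cM_\Lambda$ and $\cM_{A[s]}$, respectively. Pick $\alpha$ with
$c_\alpha\ne0$. By Lemma~\ref{lemIndep} we may compare coefficients of
$\partial^\alpha$, which gives
$$
q\,(c_\alpha b_fe-a)=(t-1)a',\qquad a\in\Lambda[t],\quad a'\in A[s,t].
$$
Setting $t=1$, we obtain $b_fe\in\Lambda$.
\end{proof}

\begin{lem}\label{lemTree}
If $f$ is indecomposable, then $\langle e,\eta\rangle$ has a pole at $-n/d$
for some $\eta\in A$.
\end{lem}

\begin{proof}
Let $\sigma_j\subseteq\{1,\ldots,n\}$ index the variables that occur in
$\ell_j$. View each $B\subseteq\{1,\ldots,n\}$ as a hypergraph whose edges are
the $\sigma_j$ contained in $B$. By hypothesis, $\{1,\ldots,n\}$ is connected.

On a connected set $B$ we build a tree with any prescribed root $k$, as
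follows. Each component $B'$ of $B\smallsetminus\{k\}$ meets some edge
$\sigma_j\subseteq B$ that contains $k$. Choose $i\in B'\cap\sigma_j$, make
$i$ a child of $k$, put $j(i)=j$, and continue with $B'$ and the root $i$.
Apply this to $\{1,\ldots,n\}$, and let $B_i$ consist of $i$ and its
descendants. By construction:
\begin{enumerate}
\item[(i)] if $i$ is a child of $k$, then
$\{i,k\}\subseteq\sigma_{j(i)}\subseteq B_k$;
\item[(ii)] each $\sigma_j$ has a unique element $\tau(j)$ with
$\sigma_j\subseteq B_{\tau(j)}$.
\end{enumerate}
Let $\eta=\eta_1\wedge\cdots\wedge\eta_n$, where $\eta_i=\dlog x_i$ for the
root and $\eta_i=\dlog(x_i/\ell_{j(i)})$ for the other vertices.

The flags with $\Res_\cF e\ne0$ correspond to the orderings of
$\{1,\ldots,n\}$. The level of $\ell_j$ is then the position of the last
element of $\sigma_j$. By (\ref{eqRes}), $\Res_\cF e\cdot\Res_\cF\eta$ is a
triangular determinant. It is $0$ if some non-root $i$ is last in
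$\sigma_{j(i)}$, and $1$ otherwise.

The value is $1$ exactly when every $k$ is last in $B_k$; call such an ordering
\emph{admissible}. Indeed, in an admissible ordering a non-root $i$ precedes
its parent, which lies in $\sigma_{j(i)}$. Conversely, if the last element of
some $B_k$ is $i\ne k$, then $\sigma_{j(i)}\subseteq B_k$ by (i), so $i$ is
last in $\sigma_{j(i)}$.

An initial segment $I$ of an admissible ordering is a union of sets $B_k$. By
(ii), the corresponding flat $F$ has $\lambda_F=w(I)$, where
$w(I)=\sum_{\tau(j)\in I}\lambda_j$ is additive in $I$. For any union $I$ of
sets $B_k$ we have the classical hook formula for forests,
$$
\sum\ \prod_{r=1}^{|I|}\frac1{w(\{i_1,\ldots,i_r\})}
=\prod_{k\in I}\frac1{w(B_k)},
$$
the sum being over the admissible orderings $i_1,i_2,\ldots$ of $I$. To prove
it, note that the last element is some $k$ with $B_k$ maximal in $I$. By
induction on $|I|$, the orderings ending in $k$ contribute $w(B_k)/w(I)$ times
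the right side. These $B_k$ partition $I$, which proves the formula.

Hence $\langle e,\eta\rangle=\prod_{k=1}^nw(B_k)^{-1}$, and for the root $k$
we have $w(B_k)=ds+n$.
\end{proof}

Combining Proposition~\ref{propRoots}, Lemma~\ref{lemTree} and
Theorem~\ref{thmMain}, we recover the following result.

\begin{thm}[\cite{DY}, \cite{Wu}]
Conjecture~\ref{conjND} is true. Consequently, both parts of
Conjecture~\ref{conjMon} hold for all hyperplane arrangements.
\end{thm}

\begin{example}
According to \cite[Remark~3.4]{BMT}, multiplier ideals do not detect the root
$-3/10$ of $b_f$ for
$$f=xyz(x+y)(x-y)(x+2y)(x+3y)(x+4y)(2y+z)(x+2y+z).$$
Take the tree with root $z$, child $y$ and grandchild $x$, and the form
$$\eta=\dlog\frac x{x+y}\wedge\dlog\frac y{2y+z}\wedge\dlog z.$$
Then $\langle e,\eta\rangle=1/\bigl((s+1)(7s+2)(10s+3)\bigr)$, so $-1$, $-2/7$
and $-3/10$ are roots of $b_f$.
\end{example}

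\end{document}
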